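\documentclass{amsart}
\usepackage{amsmath,amssymb,amscd}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{introthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}
\newtheorem{ex}[lemma]{Example}
\newtheorem{constr}[lemma]{Construction}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Pe}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Ah}{\mathcal{A}}
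\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\LO}{L\Omega}
\newcommand{\Hd}{\mathsf{H}}
\newcommand{\Df}{\mathsf{D}}
\newcommand{\Gs}{\mathsf{G}}
\newcommand{\Sch}{\mathrm{Sch}}
\newcommand{\Zar}{\mathrm{Zar}}
\newcommand{\cdh}{\mathrm{cdh}}
\newcommand{\eh}{\mathrm{eh}}
\newcommand{\h}{\mathrm{h}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Differential forms in the cdh-topology over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14F10 (primary), 13D03, 14B05, 14F20 (secondary)}
\keywords{differential forms, cdh-topology, cotangent complex, regular schemes, mixed characteristic, Du Bois complex}

\begin{abstract}
We show that a Noetherian scheme is regular if and only if all derived exterior powers of its cotangent complex over $\Z$ satisfy $\cdh$-descent. The same holds for the $\eh$-topology. There is no restriction on the characteristic or the ramification, and resolution of singularities is not assumed. As an application we consider the Du Bois complex in mixed characteristic.
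\end{abstract}
\maketitle

\section*{Introduction}
This note is about descent for differential forms along blow-ups, on schemes which need not contain a field. We determine exactly which Noetherian schemes have this property.

The theory of $\h$-differentials of Huber and J\"order rests on a comparison theorem (\cite{HJ14} Theorem 3, and Theorem 3.6 for $i=0$). For a smooth variety $X$ in characteristic zero,
\[ H^i_\h(X,\Omega^j_\h)=H^i_\eh(X,\Omega^j_\eh)=H^i_\Zar(X,\Omega^j_X)\ .\]
Its proof depends on Hironaka's theorem. Outside characteristic zero, the closest results in the literature are the following.
\begin{itemize}
\item Geisser proves the second equality over a perfect field, \emph{assuming resolution of singularities} (\cite{Gei06} Theorem 4.7).
\item Huber, Kebekus and Kelly remove this assumption for \emph{global sections} (\cite{HKK17}, \cite{HK18}).
\item Elmanto and Morrow prove the analogue for \emph{logarithmic forms} in characteristic $p$ (\cite{EM23}).
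\item Chatzistamatiou and R\"ulling show that cohomology of the \emph{structure sheaf} is invariant under projective birational morphisms between excellent regular schemes (\cite{CR15}).
\end{itemize}

Two changes are forced on us over $\Z$. The $\h$-topology is too fine, because Frobenius is an $\h$-cover; we use $\tau=\cdh$ or $\tau=\eh$. Moreover, descent fails for K\"ahler forms already on $\A^1_\Z$ (Example \ref{ex_kahler}). We use the derived forms $\LO^j_X=\bigwedge^jL_{X/\Z}$ instead. Let $\rho_X$ be the morphism from the $\tau$-site of $X$ to its small Zariski site.

\begin{introthm}[Section \ref{sec_regular}]\label{thm1}
Let $X$ be a regular Noetherian scheme. Then $\LO^j_X\to R\rho_{X*}\LO^j_\tau$ is a quasi-isomorphism for every $j\geq0$. In particular,
\[ H^i_\Zar(X,\LO^j_X)=H^i_\cdh(X,\LO^j_\cdh)=H^i_\eh(X,\LO^j_\eh)\quad\text{for all $i,j$.}\]
\end{introthm}

The case of main interest is that of forms of positive degree in mixed characteristic, where $X$ may be ramified and its special fibers may be arbitrarily singular. The comparison over a field follows formally (Corollary \ref{cor_relative}). The class of schemes cannot be enlarged:

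\begin{introthm}[Section \ref{sec_singular}]\label{thm2}
Let $X$ be a Noetherian scheme and $x\in X$ a singular point. Then, for all sufficiently large $j$, the map $\LO^j_X\to R\rho_{X*}\LO^j_\tau$ is not a quasi-isomorphism at $x$.
\end{introthm}

Over a field, arguments of this kind go back to work on Vorst's conjecture (\cite{CHW08}, \cite{KST21}). They use that forms of large degree vanish locally for the $\cdh$-topology. This is false in mixed characteristic. We show instead that forms of large degree are locally \emph{periodic} modulo $p$. The periodicity operator is built from the Frobenius--Witt differentials of Saito \cite{Sai22}. Related characterizations of regularity are given there and in \cite{BhM23}.

The proof of Theorem \ref{thm1} has three steps. First, we dominate any modification by a local complete intersection. Second, we use the shape of this construction to treat the affine line over a valuation ring. This gives a statement about arbitrary schemes:

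\begin{introthm}[Section \ref{sec_line}]\label{thm3}
The groups $H^i_\tau(-,\LO^j_\tau)$ satisfy the projective bundle formula for $\Pe^N_T\to T$, for every quasi-compact and quasi-separated scheme $T$.
\end{introthm}

Third, a morphism from a local complete intersection to a regular scheme has a Gysin map. Hence an obstruction to descent on a regular scheme survives on every modification that is a local complete intersection. On the other hand, it dies on some modification.

\subsection*{Outline of the paper}
Sections \ref{sec_setting} and \ref{sec_tau} contain definitions and standard facts. The complete intersection models are constructed in Section \ref{sec_models}. Section \ref{sec_residual} describes the Zariski cohomology of a blow-up. Theorems \ref{thm3}, \ref{thm1} and \ref{thm2} are proved in Sections \ref{sec_line}, \ref{sec_regular} and \ref{sec_singular}. The last of these is independent of Sections \ref{sec_models} to \ref{sec_regular}. Section \ref{sec_appl} treats relative forms and the Du Bois complex.

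\section{Setting and Notation}\label{sec_setting}
Schemes are quasi-compact and quasi-separated. Complexes are objects of derived $\infty$-categories. Their tensor products and exterior powers are derived, and $M/f$ is the cone of multiplication by $f$ on a complex $M$. A presheaf on schemes is \emph{finitary} if it turns cofiltered limits with affine transition maps into colimits. Fields count as valuation rings.

A Noetherian scheme is \emph{lci} if its local rings are complete intersections. Such a scheme is Cohen--Macaulay, and every closed immersion of it into a regular scheme is a regular immersion.

We put
\[ \LO^j_X=\textstyle\bigwedge^jL_{X/\Z},\qquad \Hd^j(X)=R\Gamma_\Zar(X,\LO^j_X),\qquad H^{i,j}(X)=H^i(\Hd^j(X))\ .\]
The $\Hd^j$ are finitary and together form a presheaf of graded rings. A triangle $M'\to M\to M''$ gives a finite filtration of $\bigwedge^jM$ with graded pieces $\bigwedge^{j-a}M'\otimes\bigwedge^aM''$. We use two facts from \cite{BL22} Sections 9.1 and 9.4.
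\begin{itemize}
\item[(H1)] If $P\to X$ is the projective bundle of a vector bundle of rank $r$, then $H^{*,*}(P)$ is free over $H^{*,*}(X)$ on $1,\xi,\dots,\xi^{r-1}$, where $\xi=c_1(\Oh(1))\in H^{1,1}(P)$.
\item[(H2)] $\Hd^j$ takes the blow-up square of a regular closed immersion to a Cartesian square.
\end{itemize}
We also use two results of Gabber and Ramero (\cite{GR03} Theorem 6.5.8 and Corollary 6.5.21).
\begin{itemize}
\item[(V1)] For an extension of valuation rings $V\subset W$, the complex $L_{W/V}$ has Tor-amplitude in $[-1,0]$. That is, $H_1$ is torsion-free and the higher homology vanishes. Hence the same is true of $L_{V/\Z}$.
\item[(V2)] If a valuation ring $V$ contains a perfect field $k$, then $L_{V/k}=\Omega^1_{V/k}$, and this module is torsion-free.
\end{itemize}

\section{Differential forms in the $\cdh$- and $\eh$-topology}\label{sec_tau}
Let $\Sch_S$ be the category of finitely presented schemes over $S$. The $\cdh$-topology on it is generated by Nisnevich covers and abstract blow-ups, the $\eh$-topology by \'etale covers and abstract blow-ups. We fix one of them and call it $\tau$. The henselian, respectively strictly henselian, valuation rings over $S$ form a conservative family of points (\cite{GK15}).

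\begin{defn}
Let $\LO^j_\tau$ be the complex of $\tau$-sheaves associated with $\Spec A\mapsto\LO^j_A$, and let $\Hd^j_\tau(X)$ be its hypercohomology on $X$. The \emph{defect} $\Df^j(X)$ is the fiber of $\Hd^j(X)\to\Hd^j_\tau(X)$.
\end{defn}

The stalk of $\LO^j_\tau$ at $W$ is $\LO^j_W$, so by (V1) the complex is concentrated in degrees $[-j,0]$. It follows that $\Hd^j_\tau$ is finitary (\cite{SGA4} VI 8.7). It is invariant under reduction and takes abstract blow-up squares to Cartesian squares. The $\Df^j$ are finitary, satisfy (H2), and form a module over the $\Hd^j$.

\begin{rem}\label{rem_stalks}
Consider presheaves of complexes on $\Sch_S$ which satisfy $\tau$-descent and are uniformly bounded below. A map between two of them is an equivalence once it is so on stalks. We apply this to two kinds of presheaves:
\begin{enumerate}
\item $T\mapsto\Hd^j_\tau(T\times_SS')$ for an $S$-scheme $S'$, with stalk $\Hd^j_\tau(\Spec W\times_SS')$;
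\item $T\mapsto\Hd^j_\tau(T)\otimes_AN$ for $S=\Spec A$ and $N$ of finite Tor-amplitude, with stalk $\LO^j_W\otimes_AN$.
\end{enumerate}
The second satisfies descent because cohomology commutes with filtered colimits.
\end{rem}

\begin{lemma}\label{lem_basic}
\begin{enumerate}
\item If all local rings of $X$ are valuation rings, then $\Df^j(X)=0$.
\item If $A\to A'$ is \'etale, then $\Df^j(A')=\Df^j(A)\otimes_AA'$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The henselizations and strict henselizations of the local rings of $X$ are valuation rings. Hence the derived direct image of $\LO^j_\tau$ on the small Nisnevich, respectively \'etale, site has the same stalks as the quasi-coherent complex $\LO^j_X$.

(2) This is clear for $\Hd^j$. For $\Hd^j_\tau$ use Remark \ref{rem_stalks}, and apply (1) to $W\otimes_AA'$.
\end{proof}

Let $X$ be integral with function field $K$. For a finite set $F\subset K^\times$, let $X_F\subset X\times(\Pe^1)^F$ be the closure of the graph of $F$. The $X_F$ form a cofiltered system.

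\begin{lemma}\label{lem_efface}
Let $\Gs$ be a finitary presheaf of complexes with Zariski descent.
\begin{enumerate}
\item Let $X$ be integral and of finite type over $\Z$, or let $X=\A^1_V$ for a valuation ring $V$ of rank one. If $\Gs$ vanishes on the valuation rings of the function field of $X$, then $\colim_F\Gs(X_F)=0$. In particular, $\colim_F\Df^j(X_F)=0$.
\item Suppose that $\Gs$ takes abstract blow-up squares to Cartesian squares, and vanishes on the valuation rings of all finitely generated fields of transcendence degree at most $d$. Then $\Gs(X)=0$ for all $X$ of finite type over $\Z$ with $\dim X\leq d$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The $X_F$ are Noetherian spaces of bounded dimension. Their local-to-global spectral sequences therefore have a bounded number of columns, and we may pass to the colimit. Its $E_2$-terms are cohomology groups of the Riemann--Zariski space $\lim X_F$ (\cite{Stacks} Tag 0A37). The coefficient sheaves have stalks $H^*\Gs(W)$, with $W$ a valuation ring of the function field. These vanish.

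(2) By induction on the dimension we may assume that $X$ is integral, and we have $\Gs(X)=\Gs(X_F)$ for all $F$. Now apply (1).
\end{proof}

\begin{ex}[K\"ahler forms]\label{ex_kahler}
The $\tau$-sheafification of $\Omega^2_{-/\Z}$ has a non-zero section on $X=\Spec\Z[x]$, although $\Omega^2_X=0$. Let $Y$ be the blow-up of the point $(p,x)$. It is smooth over $\Z$ except at the origin of the chart $\Z[x,y]/(xy-p)$. Hence $\Omega^2_Y$ is a skyscraper sheaf, generated by $\omega=dx\wedge dy$. This form vanishes on the exceptional line, so it descends to a section of the $\tau$-sheaf on $X$.

Let $V$ be the localization of $\Z[\pi,u]/(\pi^pu-p)$ at $(\pi)$, a discrete valuation ring. Then $\Omega^2_V=(V/\pi^pV)\,d\pi\wedge du$. Under $x\mapsto\pi$, $y\mapsto\pi^{p-1}u$, the form $\omega$ goes to $\pi^{p-1}d\pi\wedge du$. This is non-zero, also on the strict henselization of $V$.
\end{ex}

\section{Complete intersection models}\label{sec_models}
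This section provides our substitute for resolution. The expansions we use are those of MacLane \cite{Mac36}, and closing a set of polynomials under division is familiar from quantifier elimination \cite{Coh69}. The resulting models resemble tropical compactifications \cite{Tev07}. For Cohen--Macaulay models see \cite{Kaw00}, and for complete intersections approximating a single valuation ring see \cite{Pop20}.

\begin{defn}
Let $Y$ be an integral lci scheme of finite type over $\Z$. A \emph{frame} on $Y$ is a finite family $(\Delta_a)$ of effective Cartier divisors such that, at every point, the equations of the members through that point form a regular sequence.

A non-zero rational function $f$ is a \emph{monomial} if its Cartier divisor has the form $\sum\ord_a(f)\Delta_a$ with $\ord_a(f)\in\Z$. Two monomials $f,g$ are \emph{comparable} if at every point $f/g$ or $g/f$ is regular.

An \emph{elementary blow-up} is the blow-up $\pi:Y'\to Y$ of $\Delta_a\cap\Delta_b$ for some $a\neq b$. We equip $Y'$ with the exceptional divisor $E$ and the divisors $\pi^*\Delta_a-E$, $\pi^*\Delta_b-E$ and $\pi^*\Delta_c$ for $c\neq a,b$.
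\end{defn}

\begin{lemma}[compare \cite{Gow05}]\label{lem_toric}
An elementary blow-up is again a framed scheme, and monomials remain monomials. Finitely many monomials become pairwise comparable after a sequence of elementary blow-ups.
\end{lemma}
\begin{proof}
Let $x,y$ be local equations of $\Delta_a,\Delta_b$. A chart of $Y'$ is $\Oh_Y[u]/(xu-y)$, which is lci. On it the first two new members are $x=0$ and $u=0$, and the remaining one is empty. The quotient by $x$ is $\Oh_Y/(x,y)[u]$, so the regular sequence condition holds.

It remains to make one monomial $f$ comparable with $1$. Put $m_a=\ord_a(f)$. Call $(a,b)$ \emph{bad} of weight $m_a-m_b$ if $\Delta_a$ meets $\Delta_b$ and $m_a>0>m_b$. Blow up a bad pair of maximal weight. This separates its two members, and $E$ has coefficient $m_a+m_b$. If $(E,c)$ is bad, then $(a,c)$ was bad of larger weight. If $(c,E)$ is bad, then $(c,b)$ was bad of larger weight. So the maximal weight, or the number of pairs attaining it, drops. In the end there are no bad pairs, as required.
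\end{proof}

Let $K$ be a field. For $\psi\in K[z]$ monic and non-constant, every $\varphi\in K[z]$ has a unique \emph{$\psi$-expansion} $\varphi=\sum c_i\psi^i$ with $\deg c_i<\deg\psi$.

\begin{defn}
A finite set $\Phi\subset K[z]$ of monic irreducible polynomials is \emph{saturated} if $z\in\Phi$ and the following holds. For $\varphi,\psi\in\Phi$, every non-zero coefficient of the $\psi$-expansion of $\varphi$ is a product of elements of $\Phi$ and an element of $K^\times$. The elements of $K^\times$ which occur are the \emph{constants} of $\Phi$.
\end{defn}

Every finite set of monic irreducible polynomials containing $z$ can be saturated. Indeed, treat the degrees $e$ in decreasing order. For $\deg\varphi\geq\deg\psi=e$, add the irreducible factors of the coefficients of the $\psi$-expansion of $\varphi$. These all have degree less than $e$.

\begin{prop}\label{prop_tower}
Let $S$ be a framed scheme with function field $K$. Let $\Phi=\{\varphi_0=z,\varphi_1,\dots,\varphi_n\}$ be saturated and ordered by degree. Assume that its constants are monomials on $S$. Then there are a composite $Y\to\Pe^1_S$ of blow-ups along regular immersions of codimension two and a frame on $Y$ such that:
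\begin{enumerate}
\item the monomials of $S$ and all $\varphi_l$ are monomials on $Y$;
\item one member of the frame is the integral closed subscheme with generic point $\Spec K[z]/(\varphi_n)$. It does not occur in the divisors of $\varphi_0,\dots,\varphi_{n-1}$ or of the monomials of $S$.
\end{enumerate}
\end{prop}
\begin{proof}
Frame $\Pe^1_S$ by the pull-back of the frame of $S$ and the sections $0$ and $\infty$. We treat $\varphi_1,\dots,\varphi_n$ in turn. Each step consists of elementary blow-ups followed by the addition of one member. Centers of codimension two do not meet the generic fiber $\Pe^1_K$. At every stage the complement of the frame is open in $\A^1_{S^\circ}$, where $S^\circ$ is the complement of the frame of $S$.

Suppose that $Y$ has been constructed for $\varphi_0,\dots,\varphi_k$. For $s\in S$, let $\Lambda_s\subset K(z)^\times$ be the group generated by $\Oh_{S,s}^\times$, the local equations at $s$ of the frame of $S$, and $\varphi_0,\dots,\varphi_k$. We carry along the following property, which holds at the start and is preserved by elementary blow-ups:
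\begin{itemize}
\item[$(*)$] If $y\in Y$ lies over $s$, the members through $y$ have local equations in $\Lambda_s$, and $\Oh_{Y,y}$ is a localization of $\Oh_{S,s}[\Lambda_s\cap\Oh_{Y,y}]$.
\end{itemize}

\emph{The new member.} Put $\varphi=\varphi_{k+1}$, and for $m\leq k$ consider the expansion
\[ \varphi=\sum_ic_{m,i}\,\varphi_m^i\ .\]
Each non-zero $c_{m,i}$ is a constant times a product of polynomials $\varphi_l$ with $l<m$. So the non-zero terms $c_{m,i}\varphi_m^i$ are monomials. By Lemma \ref{lem_toric} we may assume that they are pairwise comparable, for all $m$ and $i$ at once.

At a point $y$, let $\mu_m$ be a term of the $m$-th expansion which divides all its other terms. Let $\mu$ be one of the $\mu_m$ which is divisible by all of them. Then $\varphi/\mu$ is regular at $y$. For a member $\Delta_a$ through $y$ we have
\[ \ord_a(\mu)=e_a:=\max_m\min_i\ord_a(c_{m,i}\varphi_m^i)\ ,\]
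and this does not depend on $y$. Hence $H=\dv\varphi-\sum e_a\Delta_a$ is an effective Cartier divisor, with local equation $\varphi/\mu$.

\emph{Transversality.} Let $y$ be a generic point of an intersection of $r\geq1$ members. We claim that $y\notin H$. We have $\dim\Oh_{Y,y}=r$, so no further member contains $y$. Let $t_1,\dots,t_r\in\Lambda_s$ be local equations of these members. Every element of $\Lambda_s$ is uniquely of the form $ut^\alpha$ with $u\in\Oh_{Y,y}^\times$ and $\alpha\in\Z^r$. Define a homomorphism
\[ \ini:\Lambda_s\to\kappa(y)(T_1,\dots,T_r)^\times,\qquad ut^\alpha\mapsto u(y)T^\alpha\ .\]
By $(*)$, its image generates the field $\kappa(y)(T_1,\dots,T_r)$. By the dimension formula, this field has transcendence degree
\[ \trdeg(\kappa(y)/\kappa(s))+r=\dim\Oh_{S,s}+1\]
over $\kappa(s)$. Let $K_0$ be the subfield generated over $\kappa(s)$ by the images of the local equations of the frame of $S$. There are at most $\dim\Oh_{S,s}$ members through $s$. So some $\ini(\varphi_m)$ is transcendental over $K_0$.

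Choose the smallest such $m$. Then all $\ini(c_{m,i})$ are algebraic over $K_0$. Let $I\neq\emptyset$ be the set of $i$ for which $c_{m,i}\varphi_m^i/\mu_m$ is a unit at $y$. We find
\[ (\varphi/\mu_m)(y)\cdot\ini(\mu_m)=\sum_{i\in I}\ini(c_{m,i})\ini(\varphi_m)^i\neq0\ .\]
Thus $\varphi/\mu_m$ is a unit at $y$, and so is its factor $\varphi/\mu$. This proves the claim.

The intersections of members are Cohen--Macaulay, so they have no embedded points. Hence adding $H$ gives a frame. Now $\varphi$ is a monomial, and $(*)$ holds for $k+1$.

\emph{Integrality.} By the claim, the generic points of $H$ lie outside the old frame. There $H$ is given by $\varphi=0$ in $\A^1_{S^\circ}$. The polynomial $\varphi$ is monic and its coefficients $c_{0,i}$ are regular on $S^\circ$, so this locus is flat over $S^\circ$. Its generic fiber is the reduced point $\Spec K[z]/(\varphi)$, which lies on no old member. Thus $H$ is irreducible and generically reduced. Being Cohen--Macaulay, it is integral.
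\end{proof}

\begin{cor}\label{cor_lci}
Let $X$ be an integral affine scheme of finite type over $\Z$, with function field $K$, and let $F\subset K^\times$ be finite. Then there is a projective birational morphism $Y\to X$ from a framed scheme which factors through $X_F$ and makes all elements of $F$ monomials.
\end{cor}
\begin{proof}
We first find a framed scheme $\bar Y$, projective over $\Z$ with function field $K$, on which $F$ consists of monomials. We use induction on the number of generators of $K$. For a prime field take $\Spec\F_p$, or $\Spec\Z$ framed by finitely many primes. Now let $K=K'(\alpha)$.

Suppose that $\alpha=z$ is transcendental. Write the elements of $F$ as scalars times products of powers of monic irreducible polynomials. Choose a saturated set $\Phi$ containing these polynomials. By induction there is a model $S$ of $K'$ on which the scalars and the constants of $\Phi$ are monomials. Apply Proposition \ref{prop_tower}.

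Suppose that $\alpha$ is algebraic, with minimal polynomial $g$ of degree at least two. Write the elements of $F$ as polynomials in $\alpha$ of degree less than $\deg g$. Proceed as before, with $g$ added before saturating. It is then the last element of $\Phi$. Let $\bar Y$ be the member in Proposition \ref{prop_tower} (2), framed by the restrictions of the other members.

Finally, enlarge $F$ by non-zero generators $x_1,\dots,x_n$ of the ring $\Oh(X)$. By Lemma \ref{lem_toric} we may assume that each element of $F$ defines a morphism $\bar Y\to\Pe^1$. Take for $Y$ the open subscheme where all $x_i$ are regular.
\end{proof}

\section{Residual classes}\label{sec_residual}
In this section we work in the Zariski topology. Let $\Ah=[\A^1/\Gm]$. Effective Cartier divisors $E_1,\dots,E_n$ on a scheme $Y$ define a morphism $Y\to\Ah^n$. Its cotangent complex is the logarithmic cotangent complex $L_Y(\log E_\bullet)$ (compare \cite{Ols05}). The transitivity triangle reads
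\begin{equation}\label{eq_log}
L_{Y/\Z}\to L_Y(\log E_\bullet)\to\bigoplus_l\Oh_{E_l}\ .
\end{equation}

\begin{defn}
Let $E\subset Y$ be an effective Cartier divisor. A class in $H^{i,j}(Y)$ is \emph{residual along $E$} if it maps to zero in $H^i(Y,\bigwedge^jL_Y(\log E))$.
\end{defn}

Residual classes pull back to residual classes whenever $E$ pulls back to a Cartier divisor.

\begin{lemma}\label{lem_kill}
Let $u\in H^{i,j}(Y)$ be residual along $E=E_1+\dots+E_n$. If $\eps\in\Oh(Y)$ vanishes on every $E_l$, then $\eps^{j^2}u=0$.
\end{lemma}
\begin{proof}
The multiplication $\Ah^n\to\Ah$ gives a map $L_Y(\log E)\to L_Y(\log E_\bullet)$. So $u$ comes from the cohomology of the cone of $\LO^j_Y\to\bigwedge^jL_Y(\log E_\bullet)$. By \eqref{eq_log}, this cone is filtered with graded pieces $\LO^{j-a}_Y\otimes\bigwedge^a(\bigoplus\Oh_{E_l})$ for $1\leq a\leq j$. As $\eps$ is zero on $\bigoplus\Oh_{E_l}$, the $a$-th piece is killed by $\eps^a$.
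\end{proof}

Note that the exponent does not depend on $n$.

\begin{lemma}\label{lem_blowup}
Let $\pi:Y\to X$ be the blow-up of a regular closed immersion $Z\subset X$ of positive codimension, with exceptional divisor $E$. Then $\pi^*:H^{i,j}(X)\to H^{i,j}(Y)$ is injective. Every class on $Y$ is the sum of a class from $X$ and a class which is residual along $E$.
\end{lemma}
\begin{proof}
The square
\[\begin{CD}
\LO^j_Y@>>>\bigwedge^jL_{Y/\Ah}\\
@VVV@VVV\\
\LO^j_E@>>>\bigwedge^jL_{E/B\Gm}
\end{CD}\]
is Cartesian. Indeed, this is a local question, so let $Y=\Spec A$ and $E=\{x=0\}$. A simplicial resolution reduces us to the case of a polynomial algebra $A$ over $\Z[x]$. Then both vertical maps are surjective with kernel $x\,\Omega^j_A(\log x)$.

The class $\xi=-c_1(\Oh(E)|_E)$ comes from $B\Gm$, so the lower map kills all multiples of $\xi$. By the Cartesian square, each multiple of $\xi$ is the restriction of a residual class on $Y$. By (H1),
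\[ H^{*,*}(E)=H^{*,*}(Z)+\xi\cdot H^{*,*}(E)\ ,\]
and $H^{*,*}(Z)$ injects into $H^{*,*}(E)$. So the long exact sequence of (H2) breaks up into short exact sequences
\[ 0\to H^{i,j}(X)\to H^{i,j}(Y)\oplus H^{i,j}(Z)\to H^{i,j}(E)\to0\ ,\]
and both assertions follow.
\end{proof}

\section{The affine line over a valuation ring}\label{sec_line}
For $j=0$ and rank one, the next result is close to the vanishing theorems for the closed disc of Bartenwerfer \cite{Bar82} and van der Put \cite{vdP82}.

\begin{thm}\label{thm_line}
For every valuation ring $V$ and every $j$, we have $\Df^j(\A^1_V)=0$.
\end{thm}

The main point is the following lemma. Throughout, $X=\A^1_V$ with coordinate $z$.

\begin{lemma}\label{lem_almost}
Let $V$ be of rank one and not discrete, with maximal ideal $\m$. Then
\[ H^{i,j}(X)\to\colim_FH^{i,j}(X_F)\]
is injective, and its cokernel is killed by $\m$.
\end{lemma}
\begin{proof}
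Fix $F$. The scheme $X_F$ is the limit, with affine transition maps, of the schemes $(\A^1_A)_F$, where $A$ runs through the large finitely generated subrings of $V$.

Fix such an $A$. Corollary \ref{cor_lci}, Proposition \ref{prop_tower} and Lemma \ref{lem_toric} give a projective birational morphism $S\to\Spec A$ and a composite $Y\to\A^1_S$ of blow-ups along regular immersions of codimension two, such that $Y$ maps to $(\A^1_A)_F$. By the valuative criterion, $\Spec V$ lifts to $S$. Let $F'\supset F$ contain the ratios of a system of homogeneous coordinates of $Y$ over $\A^1_S$. Then $X_{F'}\to\A^1_S$ lifts to $Y$.

Suppose that $u\in H^{i,j}(X)$ dies on $X_F$. For large $A$, it comes from a class on $\A^1_A$ which dies on $(\A^1_A)_F$, hence on $Y$. By Lemma \ref{lem_blowup} this class dies on $\A^1_S$. So $u=0$.

Now let $u\in H^{i,j}(X_F)$. For large $A$ it comes from $(\A^1_A)_F$. Apply Lemma \ref{lem_blowup} to each blow-up in $Y\to\A^1_S$, and pull back to $X_{F'}$. There $u$ is a sum of a class from $X$ and of classes which are residual along divisors not meeting the generic fiber.

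Let $E$ be such a divisor and $0\neq\eps\in\m$. As $V$ has rank one, $E\leq n\dv\eps$ for some $n$. Add to $F'$ the elements $x/\eps^l$, where $0\leq l\leq n$ and $x$ runs through equations of $E$ on a finite open cover. Then the ideals $(x,\eps^l)$ define Cartier divisors
\[ 0=G_0\leq G_1\leq\dots\leq G_n=E\qquad\text{with}\qquad G_l-G_{l-1}\leq\dv\eps\ .\]
By Lemma \ref{lem_kill}, the class $\eps^{j^2}u$ comes from $X$ in the colimit. Since $V$ is not discrete, every element of $\m$ is divisible by some $\eps^{j^2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_line}]
As $\Df^j$ is finitary, we may assume that $\Frac V$ is finitely generated. Then $V$ has finite rank, and we use induction on it. Rank zero is covered by Lemma \ref{lem_basic}.

\emph{Discrete valuation rings.} The scheme $X$ is regular of dimension two. So each $X_F$ is dominated by a sequence of blow-ups of closed points (\cite{Stacks} Tag 0AHH). By (H2) and Lemma \ref{lem_basic} (1), these blow-ups do not change $\Df^j$. Hence $\Df^j(X)\to\Df^j(X_F)$ is injective on cohomology, and Lemma \ref{lem_efface} applies.

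\emph{Rank one, not discrete.} The ideal $\m$ is flat and idempotent. Put $\kappa=V/\m$. Let $Q$ and $Q_\tau$ be the colimits over $F$ of the cones of $\Hd^j(X)\to\Hd^j(X_F)$ and $\Hd^j_\tau(X)\to\Hd^j_\tau(X_F)$. By Lemma \ref{lem_efface}, the fiber of $Q\to Q_\tau$ is $\Df^j(X)[1]$.

The cohomology of $Q$ is killed by $\m$, by Lemma \ref{lem_almost}. So is that of $Q_\tau$. Indeed, $X_F$ is flat and of finite type over $V$, hence finitely presented, and $X_F\to X$ is an isomorphism on generic fibers. For $0\neq\eps\in\m$, the abstract blow-up square with center $\eps=0$ shows that $Q_\tau$ is a complex of $V/\eps V$-modules. Thus the cohomology of $\Df^j(X)$ is killed by $\m^2=\m$. It follows that $\m\otimes_V\Df^j(X)=0$, that is,
\[ \Df^j(X)=\Df^j(X)\otimes_V\kappa\ .\]

We claim that the right hand side is $\Df^j(\A^1_\kappa)$, which vanishes. We have $\kappa\otimes_V\kappa=\kappa$, hence $L_{\kappa/V}=0$. Therefore $\LO^j_W\otimes_V\kappa=\LO^j_{W/\m W}$ for every $V$-algebra $W$ which is flat or killed by $\m$. Taking $W=V[z]$ settles the claim for $\Hd^j$. The formula also applies to every valuation ring $W$ over $V$. In this case $\m W$ is a radical ideal, because every element of $\m$ is divisible by the square of another. So $W/\m W$ is a valuation ring or zero. Lemma \ref{lem_basic} (1) and Remark \ref{rem_stalks} now give $\Hd^j_\tau(X)\otimes_V\kappa=\Hd^j_\tau(\A^1_\kappa)$.

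\emph{Higher rank.} Let $\p$ be the prime of height one, and choose $f$ with $V[1/f]=V_\p$. Then $f\p=\p$. If $I\subset W$ is an ideal of a $V$-algebra on which $f$ acts bijectively, then $W\to W/I$ is an equivalence modulo $f$. By base change for the cotangent complex, so is $\LO^j_W\to\LO^j_{W/I}$.

This applies to $W=V[z]$ and $I=\p[z]$. It also applies to a valuation ring $W$ over $V$ and $I=\sqrt{\p W}$. Indeed, if $f=0$ in $W$, then $I=0$. Otherwise $w^n\in\p W=f^n\p W$ implies $w/f\in I$. As before, Remark \ref{rem_stalks} gives
\[ \Df^j(X)/f=\Df^j(\A^1_{V/\p})/f\ ,\]
which vanishes by induction. By Lemma \ref{lem_basic} (2) and the case of rank one,
\[ \Df^j(X)=\Df^j(X)[1/f]=\Df^j(\A^1_{V_\p})=0\ .\qedhere\]
\end{proof}

\begin{cor}\label{cor_pbf}
Let $T$ be a scheme and $V$ a valuation ring.
\begin{enumerate}
\item $\Hd^j_\tau(\A^1_T)=\Hd^j_\tau(T)[z]\oplus\Hd^{j-1}_\tau(T)[z]\,dz$, and likewise for $\Df^j$.
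\item If $X$ is smooth over $V$, then $\Df^j(X)=0$.
\item The powers of $h=c_1(\Oh(1))$ induce an equivalence
\[ \bigoplus_{l=0}^N\Hd^{j-l}_\tau(T)[-l]\to\Hd^j_\tau(\Pe^N_T)\ ,\]
and likewise for $\Df^j$. In particular, Theorem \ref{thm3} holds.
\end{enumerate}
\end{cor}
\begin{proof}
The formulas in (1) and (3) hold for $\Hd^j$. By Remark \ref{rem_stalks}, it suffices to check them for $\Hd^j_\tau$ when $T$ is the spectrum of a valuation ring. So (1) follows from Theorem \ref{thm_line}. By iteration $\Df^j(\A^N_V)=0$. Lemma \ref{lem_basic} (2) and Zariski descent then give (2), and (2) gives (3).
\end{proof}

\section{Cohomology of regular schemes}\label{sec_regular}
The next argument adapts the construction of Gysin maps without $\A^1$-invariance, due to Tang \cite{Tan26} in the setting of Annala, Hoyois and Iwasa \cite{AHI25}. For a presheaf $\Gs$ and a closed subscheme $B\subset W$, we write $\Gs(W,B)$ for the fiber of $\Gs(W)\to\Gs(B)$.

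\begin{prop}\label{prop_gysin}
Let $X$ be an integral Noetherian scheme and $Y\subset P=\Pe^N_X$ a regular closed immersion, where $N\geq1$. Assume that $Y$ is integral and $Y\to X$ is birational. Then $\Df^j(X)\to\Df^j(Y)$ is injective on cohomology.
\end{prop}
\begin{proof}
Let $W$ be the blow-up of $P\times\Pe^1$ along $Y\times0$, with exceptional divisor $E$. The strict transform $B$ of $P\times0$ is the blow-up of $P$ along $Y$. The scheme $E$ is a $\Pe^N$-bundle over $Y$, and $E'=E\cap B$ is a hyperplane subbundle. Let $P_\infty\subset W$ be the fiber over $\infty$. The two blow-ups have the same center. So for $\Gs=\Hd^*$ and $\Gs=\Df^*$, (H2) gives a triangle
\begin{equation}\label{eq_def}
\Gs(P\times\Pe^1,P\times0)\to\Gs(W,B)\to\Gs(E,E')\ .
\end{equation}

Take $\Gs=\Hd^N$. The composite
\[ H^{*,N}(P\times\Pe^1,P\times0)\to H^{*,N}(P\times\Pe^1)\to H^{*,N}(W)\]
is injective by Lemma \ref{lem_blowup}. So the first map of \eqref{eq_def} is injective on cohomology, and the second is surjective. By (H1) there is a class $t\in H^{N,N}(E,E')$ whose image on $E$ is a monic polynomial of degree $N$ in $\xi$, with coefficients from $Y$. Lift it to $\vartheta\in H^{N,N}(W,B)$, and write
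\[ \vartheta|_{P_\infty}=\sum_{l=0}^Na_lh^l,\qquad a_l\in H^{N-l,N-l}(X)\ .\]

We claim that $a_N=1$. This is a function on $X$, so we may pass to the function field $K$ and to forms relative to $K$. Then $Y_K$ is a rational point and $W_K$ is smooth and projective. The divisors $P_\infty$ and $B+E$ on it are linearly equivalent. Hence
\[ a_N=\int_{P_\infty}\vartheta=\int_B\vartheta+\int_E\vartheta=0+1\ .\]

Now let $c\in H^i\Df^j(X)$ vanish on $Y$. The product $c\vartheta$ is a class of $\Df^{j+N}(W,B)$. Its image in $\Df^{j+N}(E,E')$ is $c|_Y\cdot t=0$. By \eqref{eq_def}, it comes from a class on $P\times\Pe^1$ which vanishes on $P\times0$. By Corollary \ref{cor_pbf} (3), the restrictions of any class to $P\times0$ and to $P\times\infty$ agree. So
\[ 0=c\vartheta|_{P_\infty}=\sum_l c\,a_lh^l\ .\]
By Corollary \ref{cor_pbf} (3) again, $c=c\,a_N=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
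First let $X$ be regular, integral, affine and of finite type over $\Z$. Let $c\in H^i\Df^j(X)$. By Lemma \ref{lem_efface} it dies on some $X_F$. By Corollary \ref{cor_lci} it dies on an integral lci scheme $Y$ which is projective and birational over $X$. Choose a closed immersion $Y\subset\Pe^N_X$. It is a regular immersion because $\Pe^N_X$ is regular. Proposition \ref{prop_gysin} gives $c=0$.

As the regular locus of a scheme of finite type over $\Z$ is open, $\Df^j$ vanishes on all regular local rings essentially of finite type over $\Z$. By Popescu's theorem \cite{Pop19}, every regular local ring is a filtered colimit of such rings. So $\Df^j$ vanishes on all regular local rings. The stalk at $x$ of the fiber of $\LO^j_X\to R\rho_{X*}\LO^j_\tau$ is $\Df^j(\Oh_{X,x})$, and the theorem follows. \qed

\section{Cohomology of singular schemes}\label{sec_singular}

\subsection{Periodicity}
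Fix a prime $p$. Derived divided powers $\Gamma^j$ are defined for all complexes over an animated ring, and they commute with base change. Over an ordinary ring, on a bounded complex of flat modules in non-negative degrees, they are computed termwise on the associated cosimplicial module. Natural transformations between polynomial functors extend in the same way, and $\Gamma^j(N[-1])=(\bigwedge^jN)[-j]$. For all this see \cite{Ill71} I.4.3, \cite{BrM19} Section 3 and \cite{Pet23} Section 2.

For a ring $A$, let $\bar A$ be the derived tensor product $A\otimes_\Z\F_p$, and put $M_A=L_{A/\Z}\otimes_A\bar A[-1]$. Then $\Gamma^j(M_A)=(\LO^j_A/p)[-j]$. We write $\Fr^*$ for pull-back by Frobenius.

\begin{constr}
Following \cite{Sai22}, let $F\Omega_A$ be the $A/pA$-module generated by symbols $w(a)$ for $a\in A$, subject to
\begin{align*}
w(ab)&=a^pw(b)+b^pw(a),\\
w(a+b)&=w(a)+w(b)-\sum_{0<i<p}\tfrac1p\tbinom pi\,a^ib^{p-i}\,w(p)\ .
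\end{align*}
If $A$ is a polynomial ring over $\Z$, this module is free on $w(p)$ and the symbols of the variables. This gives a natural exact sequence
\[ 0\to\bar A\xrightarrow{w(p)}F\Omega_A\to\Fr^*\Omega^1_{\bar A}\to0\ .\]
By simplicial resolution, its boundary map extends to a natural $\bar A$-linear map
\[ \lambda_A:\Fr^*M_A\to\bar A\]
for all rings $A$. For $A=\F_p$ the source is free of rank one, and $\lambda_A$ is an equivalence, since $w(p)=w(0)=0$ in $F\Omega_{\F_p}$.

For $j\geq p$, the rule $\gamma_j(x)\mapsto\gamma_{j-p}(x)\otimes\Fr^*(x)$ defines a natural transformation $\Gamma^j(M)\to\Gamma^{j-p}(M)\otimes\Fr^*M$. Composing with $\lambda_A$ we obtain a natural $\bar A$-linear map
\[ \theta:\LO^j_A/p\to(\LO^{j-p}_A/p)[p]\ .\]
For $j=p$, such a composite occurs in the work of Petrov \cite{Pet23}.
\end{constr}

\begin{prop}\label{prop_period}
Let $V$ be a valuation ring of a finitely generated field of transcendence degree at most $d$. Then $\theta$ is an equivalence on $V$ for $j\geq d+p+2$.
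\end{prop}
\begin{proof}
We may assume that $p$ is not a unit in $V$. Extend $V$ to a valuation ring $V'$ of an algebraic closure of $\Frac V$, and put $B=V'/pV'$. As $V/pV\to B$ is faithfully flat, we may check the assertion after base change along $\bar V\to B$.

The $p$-completion of $V'$ is perfectoid. So the $p$-completion of $L_{V'/\Z}[-1]$ is free of rank one over it (\cite{BMS19} Proposition 4.19). Fix an identification $M_{V'}\otimes_{\bar V'}B=B$. Then $\lambda_{V'}$ becomes multiplication by some $u\in B$. This is a unit. Indeed, let $\kappa'$ be the residue field of $V'$. We have $L_{\kappa'/V'}=0$ and $L_{\kappa'/\F_p}=0$. By naturality, $\lambda_{V'}$ and $\lambda_{\F_p}$ agree after base change to $\kappa'$.

Put $M=M_V\otimes_{\bar V}B$ and $N=L_{V'/V}\otimes_{V'}B[-1]$. Every element of $V'$ is a $p$-th power, so $\Omega^1_{V'/V}$ is $p$-divisible. Together with (V1), this shows that $N$ is a flat module in degree zero. By the transitivity triangle,
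\[ M=[B\to N]\qquad\text{in degrees $0$ and $1$.}\]
By naturality, $\lambda_V$ becomes $u$ times the Frobenius pull-back of the projection $M\to B$.

Consider the cosimplicial module of $M$. Its terms have the form $C\oplus Be$, where the modules $C$ form the cosimplicial module of $N[-1]$. For $c\in\Gamma^{j-m}(C)$, the map $\theta$ sends $c\,\gamma_m(e)$ to $u\,c\,\gamma_{m-p}(e)$ if $m\geq p$, and to zero otherwise. So $\theta$ is termwise surjective. Its kernel is filtered with graded pieces
\[ \Gamma^a(N[-1])=(\textstyle\bigwedge^aN)[-a],\qquad j-p<a\leq j\ .\]
It remains to show that $\bigwedge^aN=0$ for $a>d+2$.

Put $\Omega=\Omega^1_{V/\Z}\otimes_VV'$. The cokernel of $B\to N$ is $\Omega/p\Omega$. So it suffices to show that every finitely generated submodule of $\Omega$ is generated by $d+1$ elements. Such a submodule is the direct sum of its torsion and a free module of rank at most $d$. In characteristic $p$ there is no torsion, by (V2).

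In mixed characteristic, $H_1(L_{V'/V})$ and $H_1(L_{V'/\Z})$ are torsion-free by (V1) and vanish generically. Hence they are zero. So $\Omega\subset\Omega^1_{V'/\Z}$, and the $p^n$-torsion of $\Omega^1_{V'/\Z}$ is $H_1(L_{V'/\Z}/p^n)\cong V'/p^nV'$. There is no other torsion, by (V2) for $V'[1/p]$. Finitely generated submodules of $V'/p^nV'$ are cyclic, and we are done.
\end{proof}

\begin{cor}\label{cor_period}
Let $A$ be a finitely generated ring of dimension at most $d$. Then $\Hd^j_\tau(A)\otimes\Q=0$ for $j>d$, and
\[ \theta:\Hd^j_\tau(A)/p\to(\Hd^{j-p}_\tau(A)/p)[p]\]
is an equivalence for $j\geq d+p+2$.
\end{cor}
\begin{proof}
Apply Lemma \ref{lem_efface} (2) to $\Hd^j_\tau\otimes\Q$ and to the fiber of $\theta$. They vanish on the relevant valuation rings by Lemma \ref{lem_basic} (1), (V2) and Proposition \ref{prop_period}.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
Let $R=\Oh_{X,x}$, with residue field $k$. A Noetherian local ring is regular if and only if $H_2(L_{k/R})=0$ (\cite{And74}). We have $H_2(L_{k/\Z})=0$ by (V1). So the transitivity sequence provides a non-zero class
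\[ \sigma\in H_1(L_{R/\Z}\otimes_Rk)\]
which dies in $H_1(L_{k/\Z})$. It comes from a class $\sigma_0\in H_1(L_{A/\Z}\otimes_Ak)$ for some finitely generated subring $A\subset R$.

View $\sigma_0$ as a map $k[1]\to L_{A/\Z}\otimes_Ak$. Since $\bigwedge^j(k[1])=k[j]$, it induces classes
\[ \gamma_j(\sigma_0)\in H_j(\LO^j_A\otimes_Ak)\ .\]
Their images $\gamma_j(\sigma)\in H_j(\LO^j_R\otimes_Rk)$ are non-zero. Indeed, $k$ is a field, so $\sigma:k[1]\to L_{R/\Z}\otimes_Rk$ is split injective, and hence so are its exterior powers.

On the other hand, $\gamma_j(\sigma_0)$ dies in $\Hd^j_\tau(A)\otimes_Ak$ for large $j$. If $k$ has characteristic zero, this complex vanishes by Corollary \ref{cor_period}. Suppose that $k$ has characteristic $p$. The base change of $\lambda_A$ to $k$ factors through that of $\lambda_k$, so it kills $\Fr^*\sigma_0$. Hence $\theta(\gamma_j(\sigma_0))=0$. By Corollary \ref{cor_period}, $\theta$ is an equivalence on $\Hd^j_\tau(A)\otimes_Ak$, and the assertion follows.

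Thus, for large $j$, the non-zero class $\gamma_j(\sigma)$ dies in $\Hd^j_\tau(R)\otimes_Rk$. So the $R$-linear map $\LO^j_R\to\Hd^j_\tau(R)$ is not an equivalence. This is the stalk at $x$ of the map in the theorem. \qed

\section{Application: Relative forms and the Du Bois complex}\label{sec_appl}

\begin{cor}[Relative forms]\label{cor_relative}
Let $\Lambda$ be a regular Noetherian ring and $X$ a regular Noetherian $\Lambda$-scheme. Then
\[ H^i_\Zar(X,\textstyle\bigwedge^jL_{X/\Lambda})=H^i_\tau(X,\bigwedge^jL_{-/\Lambda})\ .\]
\end{cor}
\begin{proof}
On $\Lambda$-schemes, $\LO^j$ is filtered with graded pieces $\LO^a_\Lambda\otimes_\Lambda\bigwedge^{j-a}L_{-/\Lambda}$. The complexes $\LO^a_\Lambda$ have finite Tor-amplitude, so tensoring with them commutes with both kinds of cohomology. By induction on $j$, the comparison holds for the pieces with $a>0$. By Theorem \ref{thm1} it then holds for $a=0$.
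\end{proof}

If $X$ is smooth over $\Lambda$, for instance over the ring of integers of a number field or of a $p$-adic field, the left hand side is the usual Hodge cohomology $H^i(X,\Omega^j_{X/\Lambda})$. If $\Lambda$ is a perfect field, the right hand side is the cohomology of the sheafified K\"ahler forms, by (V2). In characteristic zero, $\eh$- and $\h$-cohomology of these sheaves agree (\cite{HJ14} Theorem 3.6 and Proposition 6.1), and we recover \cite{HJ14} Theorem 3.

In characteristic zero, the derived direct images of $\h$-differentials are the graded pieces of the Du Bois complex (\cite{HJ14} Section 7.2). The next statement shows that $R\rho_{X*}\LO^j_\tau$ plays this role over $\Z$.

\begin{cor}[Du Bois complex]
Let $X$ be a Noetherian scheme and $\pi:X_\bullet\to X$ an $\eh$-hypercover with all $X_n$ regular. Then
\[ R\pi_*\LO^j_{X_\bullet}=R\rho_{X*}\LO^j_\eh\ .\]
In particular, the left hand side does not depend on the hypercover. The natural map $\LO^j_X\to R\pi_*\LO^j_{X_\bullet}$ is a quasi-isomorphism for all $j$ if and only if $X$ is regular.
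\end{cor}
\begin{proof}
Use cohomological descent for the bounded complex $\LO^j_\eh$, and apply Theorem \ref{thm1} to each $X_n$. The last assertion combines Theorems \ref{thm1} and \ref{thm2}.
\end{proof}

\begin{rem}
By Lemma \ref{lem_basic} (2), the sheaves $R^i\rho_{X*}\LO^j_\tau$ are quasi-coherent on every scheme. We do not prove that they are coherent on singular schemes of finite type over $\Z$.
\end{rem}

\begin{thebibliography}{BMS19}
\bibitem[AHI25]{AHI25} T. Annala, M. Hoyois and R. Iwasa, \emph{Algebraic cobordism and a Conner--Floyd isomorphism for algebraic K-theory}, J. Amer. Math. Soc. 38 (2025).
\bibitem[And74]{And74} M. Andr\'e, \emph{Homologie des alg\`ebres commutatives}, Springer, 1974.
\bibitem[Bar82]{Bar82} W. Bartenwerfer, \emph{Die strengen metrischen Kohomologiegruppen des Einheitspolyzylinders verschwinden}, Indag. Math. 44 (1982).
\bibitem[BL22]{BL22} B. Bhatt and J. Lurie, \emph{Absolute prismatic cohomology}, arXiv:2201.06120.
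\bibitem[BhM23]{BhM23} B. Bhatt and A. Mathew, \emph{Syntomic complexes and $p$-adic \'etale Tate twists}, Forum Math. Pi 11 (2023).
\bibitem[BMS19]{BMS19} B. Bhatt, M. Morrow and P. Scholze, \emph{Topological Hochschild homology and integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 129 (2019).
\bibitem[BrM19]{BrM19} L. Brantner and A. Mathew, \emph{Deformation theory and partition Lie algebras}, arXiv:1904.07352.
\bibitem[CR15]{CR15} A. Chatzistamatiou and K. R\"ulling, \emph{Vanishing of the higher direct images of the structure sheaf}, Compos. Math. 151 (2015).
\bibitem[Coh69]{Coh69} P. J. Cohen, \emph{Decision procedures for real and $p$-adic fields}, Comm. Pure Appl. Math. 22 (1969).
\bibitem[CHW08]{CHW08} G. Corti\~nas, C. Haesemeyer and C. Weibel, \emph{$K$-regularity, cdh-fibrant Hochschild homology, and a conjecture of Vorst}, J. Amer. Math. Soc. 21 (2008).
\bibitem[EM23]{EM23} E. Elmanto and M. Morrow, \emph{Motivic cohomology of equicharacteristic schemes}, arXiv:2309.08463.
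\bibitem[GK15]{GK15} O. Gabber and S. Kelly, \emph{Points in algebraic geometry}, J. Pure Appl. Algebra 219 (2015).
\bibitem[GR03]{GR03} O. Gabber and L. Ramero, \emph{Almost ring theory}, Lecture Notes in Math. 1800, Springer, 2003.
\bibitem[Gei06]{Gei06} T. Geisser, \emph{Arithmetic cohomology over finite fields and special values of $\zeta$-functions}, Duke Math. J. 133 (2006).
\bibitem[Gow05]{Gow05} R. Goward, \emph{A simple algorithm for principalization of monomial ideals}, Trans. Amer. Math. Soc. 357 (2005).
\bibitem[HJ14]{HJ14} A. Huber and C. J\"order, \emph{Differential forms in the h-topology}, Algebr. Geom. 1 (2014).
\bibitem[HKK17]{HKK17} A. Huber, S. Kebekus and S. Kelly, \emph{Differential forms in positive characteristic avoiding resolution of singularities}, Bull. Soc. Math. France 145 (2017).
\bibitem[HK18]{HK18} A. Huber and S. Kelly, \emph{Differential forms in positive characteristic, II: cdh-descent via functorial Riemann--Zariski spaces}, Algebra Number Theory 12 (2018).
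\bibitem[Ill71]{Ill71} L. Illusie, \emph{Complexe cotangent et d\'eformations I}, Lecture Notes in Math. 239, Springer, 1971.
\bibitem[Kaw00]{Kaw00} T. Kawasaki, \emph{On Macaulayfication of Noetherian schemes}, Trans. Amer. Math. Soc. 352 (2000).
\bibitem[KST21]{KST21} M. Kerz, F. Strunk and G. Tamme, \emph{Towards Vorst's conjecture in positive characteristic}, Compos. Math. 157 (2021).
\bibitem[Mac36]{Mac36} S. MacLane, \emph{A construction for absolute values in polynomial rings}, Trans. Amer. Math. Soc. 40 (1936).
\bibitem[Ols05]{Ols05} M. Olsson, \emph{The logarithmic cotangent complex}, Math. Ann. 333 (2005).
\bibitem[Pet23]{Pet23} A. Petrov, \emph{Non-decomposability of the de Rham complex and non-semisimplicity of the Sen operator}, arXiv:2302.11389.
\bibitem[Pop19]{Pop19} D. Popescu, \emph{On a question of Swan}, with an appendix by K. \v{C}esnavi\v{c}ius, Algebr. Geom. 6 (2019).
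\bibitem[Pop20]{Pop20} D. Popescu, \emph{Valuation rings as limits of complete intersection rings}, preprint, 2020.
\bibitem[vdP82]{vdP82} M. van der Put, \emph{Cohomology on affinoid spaces}, Compos. Math. 45 (1982).
\bibitem[Sai22]{Sai22} T. Saito, \emph{Frobenius--Witt differentials and regularity}, Algebra Number Theory 16 (2022).
\bibitem[SGA4]{SGA4} M. Artin, A. Grothendieck and J.-L. Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas}, Springer, 1972--73.
\bibitem[Stacks]{Stacks} The Stacks Project Authors, \emph{The Stacks Project}.
\bibitem[Tan26]{Tan26} L. Tang, \emph{The $\mathbf{P}^1$-motivic Gysin map}, arXiv:2604.24888.
\bibitem[Tev07]{Tev07} J. Tevelev, \emph{Compactifications of subvarieties of tori}, Amer. J. Math. 129 (2007).
\end{thebibliography}

\end{document}
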